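# Fused UST Branches in the Bulk and $c=-2$ Watermelon Correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study disjoint branches of the wired uniform spanning tree (UST) whose endpoints are fused, with arbitrary valences, at any number of interior and boundary points. We prove that the weight of every connection pattern has a conformally covariant scaling limit. An interior point of valence $k$ has dimension $(k^2-1)/4$, and weighting the branches by their winding produces fields with spin. The spinless limits are strictly positive, and all limits satisfy the $c=-2$ BPZ equations, of arbitrary orders, at the boundary points. In particular, all multipoint Green's functions of loop-erased random walk converge pointwise. The proof rests on an inversion of Fomin's formula that is valid on every planar graph with any number of marked faces.

## 1. Introduction

In the conformal field theory (CFT) description of a critical planar model, a point from which several curves emanate corresponds to a *watermelon* field. Karrila, Lafay, Peltola, and Roussillon [KLPR] established the boundary part of this dictionary for the UST. They asked which CFT lies behind it, and what its bulk correlation functions are.

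Their method applies when all endpoints lie on one face, where each connection probability is a finite sum of Fomin determinants. With several interior points there are in general infinitely many topological types of connections, and no such formula is known. The purpose of this article is to construct the bulk and bulk-boundary correlation functions as scaling limits, for all valences and all topological types.

### 1.1. CFT framework

Coulomb gas arguments [DSZ] predict that $k$ branches meeting at an interior point, weighted by $e^{\mathrm i\pi\sigma}$ for each cyclic shift of their endpoints, create a primary field of weights

$$h=\frac{(k+\sigma)^2-1}{8},\qquad \bar h=\frac{(k-\sigma)^2-1}{8}. \tag{1.1}$$

A boundary point of valence $s$ has weight $b=s(s+1)/2$. One expects a correlation function for each combinatorial map formed by the curves [GJNRS]. Exact continuum formulas for loop model correlations are the subject of much recent work; see, e.g., [JNRR, CJSW].

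On the lattice, Kenyon [Ken00] computed annulus crossing exponents. Beneš, Lawler, and Viklund [BLV] obtained sharp asymptotics for one interior point of valence two. Lawler and Viklund [LV] proved convergence of loop-erased random walk (LERW) in the natural parametrization, which describes its visits after spatial averaging. Berestycki, Lis, Liu, and Peltola [BLLP] studied $k$ branches and their winding around a single hole, which is shrunk after the mesh. To our knowledge, no scaling limit was known for several interior points of general valence.

### 1.2. UST framework

Consider a finite connected planar graph. Its *boundary vertices* are those on the outer face, and $V$ is the set of the others. Let $\Delta^A$ be the Laplacian $\Delta f(x)=\sum_{y\sim x}(f(x)-f(y))$ with Dirichlet conditions outside $A\subset V$. Set

$$w(A)=w^V(A):=\det\Delta^{V\setminus A}/\det\Delta^V .$$

By the matrix-tree theorem, $w(A)$ is the probability that the wired UST contains a prescribed forest that has interior vertex set $A$ and joins it to the boundary.

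Mark $n\ge1$ faces, called *holes*, bounded by disjoint cycles in $V$. On the $i$-th hole, mark $k_i\ge1$ vertices in counterclockwise order. Mark also $d\ge 0$ *groups* of consecutive boundary edges, the $j$-th containing $s_j$ edges. The marked vertices and the interior endpoints of the marked edges are the *nodes*. We assume that they are distinct and that their number is $2N$.

A *system* $\gamma$ consists of $N$ vertex-disjoint simple paths in $V$ that pair the nodes. It has an isotopy class in the disc with $n$ holes. A *cap* is an arc joining two nodes of the same hole, or of the same group, that can be deformed into the boundary of that hole, or into the boundary segment of that group.

The *twist* $\mathsf t_i$ acts on isotopy classes as follows: the arc from each node of hole $i$ first runs counterclockwise to the next node, and then follows the old arc from that node.

Fix $\sigma_1,\dots,\sigma_n\in(-1,1)$. A *pattern function* is a bounded function $\Phi$ of the isotopy class that vanishes in the presence of a cap and satisfies

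$$\Phi(\mathsf t_i\gamma)=e^{\mathrm i\pi\sigma_i}\Phi(\gamma).$$

Our object of study is

$$Z[\Phi]:=\sum_\gamma\Phi(\gamma)\,w(\gamma). \tag{1.2}$$

For $\sigma=0$, the function $\Phi$ may be the indicator of one embedded combinatorial map, or of any family of them. If every arc joins a hole to the boundary, then $Z[\Phi]$ is a connection probability for UST branches. Two adjacent nodes on a face can also be joined by their common edge, which describes a branch passing through that edge. Patterns with cycles count spanning forests.

### 1.3. Main results

#### 1.3.1. Scaling limit setup

Let $\Omega$ be a bounded Jordan domain with piecewise smooth boundary, with distinct marked points $z_1,\dots,z_n\in\Omega$ and $p_1,\dots,p_d\in\partial\Omega$. Let $\Omega^\delta$ be bounded by simple loops of $\delta\mathbb Z^2$ that converge uniformly to $\partial\Omega$. Near each $p_j$, all these boundaries are horizontal or vertical segments, and the $j$-th group converges to $p_j$.

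A *plug* $\mathbb G$ is a connected graph obtained from $\mathbb Z^2$ by deleting finitely many edges and vertices (possibly none), together with a hole and its nodes. Near $z_i$, we use a scaled translate of a fixed plug $\mathbb G_i$, placed at a lattice point tending to $z_i$.

From each hole we draw a dual path to the boundary, called a *zipper*. It starts along a path fixed in the plug, which leaves between the last and first nodes and eventually runs horizontally to the right. It then approximates a fixed smooth curve ending away from the $p_j$. The zippers are disjoint and cut the domain into a disc, so they identify the isotopy classes for different $\delta$.

#### 1.3.2. Convergence and CFT properties

Write $\mathsf h=\sum_i(h_i+\bar h_i)+\sum_jb_j$, with the weights of Section 1.1.

**Theorem 1.1.** *There are lattice constants $c(\mathbb G,\sigma)$ such that, for all valences and every pattern function $\Phi$,*

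$$\lim_{\delta\to0}\delta^{-\mathsf h}Z^\delta[\Phi]=\prod_{i=1}^n c(\mathbb G_i,\sigma_i)\;\mathcal Z_\Phi(\Omega;z,p). \tag{1.3}$$

*The function $\mathcal Z_\Phi$ is continuous in the marked points and does not depend on the plugs. For every $k$ and $\sigma$, some plug of valence $k$ has $c(\mathbb G,\sigma)\neq0$.*

**Theorem 1.2.** *The limits have the following properties.*

**(COV) Covariance.** *For conformal maps $\varphi$ between domains as above,*

$$\mathcal Z_\Phi(\Omega;z,p)=\prod_i\varphi'(z_i)^{h_i}\,\overline{\varphi'(z_i)}^{\,\bar h_i}\prod_j|\varphi'(p_j)|^{b_j}\;\mathcal Z_\Phi(\varphi(\Omega);\varphi(z),\varphi(p)).$$

*Here the initial direction of the $i$-th image zipper is turned back by the chosen branch of $\arg\varphi'(z_i)$. This formula defines $\mathcal Z_\Phi$ in the upper half-plane $\mathbb H$.*

**(POS) Positivity.** *Suppose that $\sigma=0$ and that the nodes of each plug can be joined to infinity by disjoint paths. If $\Phi\ge0$ and $\Phi\not\equiv0$, then the limit (1.3) is strictly positive.*

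**(PDE) BPZ equations.** *In $\mathbb H$, at each boundary point $p=p_j$ with valence $s=s_j$, we have, in the sense of distributions,*

$$\sum_{q=1}^{s+1}\ \sum_{\substack{m_1,\dots,m_q\geq1\\ m_1+\dots+m_q=s+1}}\frac{(-2)^{s+1-q}\,(s!)^2}{\prod_{l=1}^{q-1}(m_1+\dots+m_l)(m_{l+1}+\dots+m_q)}\,\mathcal L_{-m_1}\cdots\mathcal L_{-m_q}\mathcal Z_\Phi=0,$$

$$\mathcal L_{-m}:=\sum_{y\ne p}\Big(\frac{(m-1)h_y}{(y-p)^m}-\frac{1}{(y-p)^{m-1}}\,\partial_y\Big).$$

*Here $y$ runs over the points $z_i,\bar z_i,p_l$, with respective weights $h_y=h_i,\bar h_i,b_l$.*

Taking $k_i=2$ and $d=2$, $s_1=s_2=1$, and dividing by the excursion kernel, gives the following extension of [BLV].

**Corollary 1.3.** *The probability that LERW from $p_1$ to $p_2$ traverses given edges at $z_1,\dots,z_n$, in this order, is $\delta^{3n/4}(g_\Omega(z;p)+o(1))$. The function $g_\Omega$ is strictly positive and conformally covariant, with dimension $3/4$ at each $z_i$.*

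We also obtain sharp asymptotics of the $k$-arm probability for every $k$ (Proposition 4.1). We do not compute structure constants, and we do not prove nonvanishing for general patterns with spin.

### 1.4. Method

We use Kenyon's $\mathrm{SL}_2$ connection Laplacian [Ken11], which Kenyon and Wilson [KW] applied to connection probabilities on surfaces. The idea of extracting topological information from locally uniform convergence on a representation variety is due to Basok and Chelkak [BC]. They treated double-dimer loops, building on Dubédat [Dub], and we also follow them in using Thurston's positivity theorem [Thu].

The new step is an integral formula for arcs with fused endpoints (Theorem 2.2). It involves only connections whose eigenvalues around the holes are prescribed by the valences and spins. For these connections, the singular behavior at each hole reduces to a scalar problem, which we solve in Section 3.

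## 2. Discrete connection probabilities and an inverse Fomin type integral

This section applies to any planar graph as in Section 1.2, with zippers.

### 2.1. A Pfaffian generating function

Let $M=(M_1,\dots,M_n)\in\mathrm{SL}_2(\mathbb C)^n$. The *holonomy* $W$ of a path is the ordered product of a factor $M_i$ for each counterclockwise crossing of zipper $i$, and $M_i^{-1}$ for each clockwise crossing. On $\mathbb C^2$-valued functions with Dirichlet conditions, put

$$\Delta_Mf(x)=\sum_{y\sim x}\big(f(x)-W_{xy}f(y)\big),\qquad G_M=\Delta_M^{-1}.$$

Write $\langle v,v'\rangle=\det(v,v')$, and attach a vector $v_a\in\mathbb C^2$ to each node $x_a$. For a collection $\beta$ of loops and of arcs $a_l\to b_l$, define

$$T_\beta=\operatorname{sgn}(a_1b_1a_2b_2\cdots)\prod_{\text{arcs}}\langle v_{a_l},Wv_{b_l}\rangle\prod_{\text{loops}}\operatorname{tr}W .$$

This does not depend on the order or orientation of the curves. Summing over collections $\mathcal C$ of disjoint unoriented cycles, which in the second formula must avoid $\gamma$, we set

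$$\mathcal D=\sum_{\mathcal C}w(\mathcal C)\prod_{C\in\mathcal C}(2-\operatorname{tr}W_C),\qquad F=\sum_{\gamma,\mathcal C}T_\gamma\,w(\gamma\cup\mathcal C)\prod_{C\in\mathcal C}(2-\operatorname{tr}W_C). \tag{2.1}$$

The following is a form of the identities in [Fom, Ken11, KW]. It holds with any distinct vertices as nodes.

**Lemma 2.1.** *We have $\mathcal D^2=\det\Delta_M/(\det\Delta)^2$. If $\mathcal D\ne0$, then*

$$F=\mathcal D\cdot\operatorname{Pf}\big[\langle v_a,G_M(x_a,x_b)v_b\rangle\big]_{a,b}. \tag{2.2}$$

*Proof.* Put a pair $\chi_x$ of Grassmann variables at each vertex. Integrate $\exp\big(\frac12\sum_x\langle\chi_x,(\Delta_M\chi)_x\rangle\big)$, with or without the factor $\prod_a\langle v_a,\chi_{x_a}\rangle$. Wick's formula gives the square root of the determinant and the Pfaffian.

Now expand the exponential instead. Each vertex must be covered exactly twice. The surviving terms are therefore disjoint unions of single vertices, doubled edges, cycles, and a system $\gamma$. Their respective weights are $\deg x$, $-1$, $-\operatorname{tr}W_C$, and $T_\gamma$.

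Write $-\operatorname{tr}W_C=(2-\operatorname{tr}W_C)-2$, and let $\mathcal C$ consist of the cycles for which the first term is chosen. The remaining sum is the same expansion for the trivial connection, so it equals $\det\Delta^{V\setminus(\gamma\cup\mathcal C)}$. ∎

Put $\zeta_i=(-1)^{k_i-1}e^{\mathrm i\pi\sigma_i}$. Give all nodes of hole $i$ the same vector $v_i$, and all nodes of group $j$ the same vector $u_j$. Then $F$ restricts to the connected complex manifold

$$\mathcal Y=\big\{(M,v,u):\ v_i\ne0\text{ and }M_i^{-1}v_i=\zeta_iv_i\text{ for all }i\big\}.$$

**Theorem 2.2.** *For every pattern function $\Phi$, there is a compactly supported complex measure $\mu_\Phi$ on $\mathcal Y$, independent of the graph, such that*

$$Z[\Phi]=\int_{\mathcal Y}F\,d\mu_\Phi .$$

### 2.2. Pattern functions as analytic functionals

A *multicurve* is an isotopy class of disjoint simple arcs and noncontractible simple loops, using each node at most once. Consider polynomials in $M$ and the $v_a$ that are multilinear in a given set of the $v_a$ and invariant under the simultaneous action of $\mathrm{SL}_2$.

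The functions $T_\beta$, with $\beta$ a multicurve on those nodes, form a basis of this space. They span it by the first fundamental theorem of invariant theory and the skein relation, which resolves crossings.

For independence, cut along the zippers, with $\beta$ in minimal position. The top-degree part of $T_\beta$ is found by taking each $M_i$ of rank one. It is the bracket monomial of a noncrossing valenced link pattern in the resulting disc, and this pattern determines $\beta$. Such monomials are linearly independent by the Rumer–Teller–Weyl theorem.

We can therefore define a linear functional on the invariants multilinear in all nodes by

$$\mathcal E(T_\beta)=\Phi(\text{arcs of }\beta)\;2^{\#\text{loops of }\beta}.$$

It kills every term of (2.1) with $\mathcal C\neq\emptyset$, so

$$\mathcal E(F)=Z[\Phi]. \tag{2.3}$$

We extend $\mathcal E$ to non-invariant polynomials by first averaging over $\mathrm{SU}(2)$.

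The *bracelet* $B_\beta$ is obtained from $T_\beta$ by replacing the factor $(\operatorname{tr}W)^m$ of $m$ parallel loops by $\operatorname{tr}(W^m)$. The bracelets are again a basis.

**Theorem A** (Thurston [Thu]). *Signs can be attached to the bracelets so that the product of any two is a combination of bracelets with nonnegative coefficients. Moreover, let $\rho_0=(M,(v_a))$ come from a hyperbolic structure with a horocycle at each marked boundary point. Then $B_\beta(\rho_0)$ is the product of $e^{\ell/2}$ over the arcs and $2\cosh(m\ell/2)$ over the families of $m$ parallel loops. Here $\ell$ is geodesic length, truncated at the horocycles for arcs.*

In [Thu] this is phrased for twisted local systems. The planar framing converts them to ordinary ones and changes only signs. We may add unused marked points on the outer boundary.

**Lemma 2.3.** *The functional $\mathcal E$ is continuous for locally uniform convergence. It therefore extends to functions that are holomorphic in $M\in\mathrm{SL}_2(\mathbb C)^n$.*

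*Proof.* Choose disjoint horocycles, so that all arc lengths are nonnegative, and put

$$\Big\|\sum c_\beta B_\beta\Big\|=\sum|c_\beta|\,B_\beta(\rho_0).$$

By Theorem A, this norm is submultiplicative, and $|\mathcal E(H)|\le\|\Phi\|_\infty\|H\|$.

By Hilbert's finiteness theorem, the equivariant matrix-valued polynomials in $M$ form a finitely generated module over the invariant ones. Multiplication by $M_i^{\pm1}$ acts on a fixed generating set by a fixed matrix of invariants. Hence, for every word $W$ of length $m$,

$$\|\operatorname{tr}W\|+\|\langle v_a,Wv_b\rangle\|\le C^{m+1}.$$

Now regard each $M_i$ as a tensor in $\mathbb C^2\otimes\mathbb C^2$. For $\xi,\xi'\in\mathbb C^2$,

$$\int_{\mathrm{SU}(2)}(g\xi)_1^l\,(g\xi')_2^l\,dg=\frac{\langle \xi,\xi'\rangle^l}{l+1},$$

and the integral vanishes if the two exponents differ. By polarization, the average of a monomial of degree $m$ in $M$ is a combination of complete contractions whose coefficients have absolute sum at most one. Each contraction is, up to sign, a product of traces and brackets of words of total length $m$. So $|\mathcal E|\le C^{m+1}$ on such monomials.

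Finally, take the Peter–Weyl expansion of a holomorphic $H$ into homogeneous polynomials. By Cauchy's estimates, for every $R$ there is a compact set $K_R$ such that the coefficients of degree $m$ have absolute sum at most $C_RR^{-m}\sup_{K_R}|H|$. Choosing $R>C$ finishes the proof. ∎

### 2.3. Proof of Theorem 2.2

An invariant that is antisymmetric in two neighboring nodes of one hole or group is divisible by their bracket. It is therefore a combination of multicurves with a cap, and $\mathcal E$ kills it. Thus $\mathcal E$ is symmetric in the nodes of each hole and each group. It depends only on the restriction to equal vectors, which is homogeneous of degree $k_i$ in $v_i$ and $s_j$ in $u_j$.

Displaying only the vectors $\xi_1,\dots,\xi_k$ at hole $i$, the definition of the twist gives

$$T_{\mathsf t_i\beta}(\xi_1,\dots,\xi_k)=(-1)^{k-1}\,T_\beta(M_i^{-1}\xi_k,\xi_1,\dots,\xi_{k-1}).$$

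The twist rule for $\Phi$ now yields

$$\mathcal E\big(\langle H,\ M_i^{-1}v_i-\zeta_iv_i\rangle\big)=0 \tag{2.4}$$

for every equivariant $\mathbb C^2$-valued polynomial $H$ of degree $k_i-1$ in $v_i$. By averaging and Lemma 2.3, this holds for all holomorphic $H$ of these degrees.

Treat the dependence on $u$ coefficientwise. Our functions are then holomorphic sections of $\mathcal O(k)=\mathcal O(k_1,\dots,k_n)$ on

$$X=(\mathrm{SL}_2(\mathbb C)\times\mathbb P^1)^n.$$

The map $M_i\mapsto M_i^{-1}v_i$ is a submersion onto $\mathbb C^2\setminus\{0\}$. Hence the $2n$ equations defining $\mathcal Y$ cut out a submanifold $Y\subset X$ transversally.

Their Koszul complex resolves $\mathcal O_Y(k)$ by sums of line bundles $\mathcal O(k_1-j_1,\dots,k_n-j_n)$, with $0\le j_i\le2$. All these degrees are at least $-1$, because $k_i\ge1$. By Cartan's Theorem B and the Künneth formula, these bundles have no higher cohomology on $X$. Consequently the restriction map

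$$H^0(X,\mathcal O(k))\longrightarrow H^0(Y,\mathcal O(k))$$

is surjective, and its kernel is spanned by the sections appearing in (2.4).

By the open mapping theorem for Fréchet spaces, $\mathcal E$ descends to a continuous functional on $H^0(Y,\mathcal O(k))$. The Hahn–Banach and Riesz theorems represent it by a compactly supported measure on $\mathcal Y$. The construction never used the graph, and (2.3) concludes the proof. ∎

## 3. Scaling limit results

By Theorem 2.2, it suffices to prove locally uniform convergence of $\delta^{-\mathsf h}F^\delta$ on $\mathcal Y$. We use freely the Harnack, gradient, and Beurling estimates for discrete harmonic functions. The letter $\eta$ denotes a positive exponent that may change from line to line.

### 3.1. Scalar analysis at one hole

Fix a plug, in lattice units, and $\zeta=e^{2\pi\mathrm i\alpha}$ with $0\le\alpha<1$. A function is *$\zeta$-harmonic* if it is harmonic and is multiplied by $\zeta$ under counterclockwise continuation around the hole. Its modulus is subharmonic. We denote the corresponding Laplacian and Green's function by $\Delta_\zeta$ and $G_\zeta$.

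In the continuum, a bounded $\zeta$-harmonic function near $0$ has an expansion

$$f=\sum_{\lambda\in\alpha+\mathbb Z}a_\lambda(f)\,e_\lambda,\qquad e_\lambda(re^{\mathrm i\theta})=r^{|\lambda|}e^{\mathrm i\lambda\theta}.$$

**Lemma 3.1.** *There are $\zeta$-harmonic functions $E_\lambda=e_\lambda+o(|x|^{|\lambda|})$ on the plug with the following property. Let $L>0$ differ from all $|\lambda|$, and let $f$ be $\zeta$-harmonic in the ball $B_R$, with $|f|\le1$. Then there are numbers $a_\lambda=O(R^{-|\lambda|})$ such that*

$$\Big|f(x)-\sum_{|\lambda|<L}a_\lambda E_\lambda(x)\Big|\le C\Big(\frac{1+|x|}R\Big)^L,\qquad x\in B_R. \tag{3.1}$$

*If $f_R(R\,\cdot)\to f_\infty$ locally uniformly off $0$, then $R^{|\lambda|}a_\lambda\to a_\lambda(f_\infty)$.*

*Proof.* We first solve $\Delta_\zeta g=q$ for $q=O(|x|^{-3})$.

Suppose $\zeta\neq1$. Going once around the hole bounds the squared value of a function at a node by a constant times its energy. Effective resistances grow logarithmically, so

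$$|G_\zeta(x,y)|\le G_\zeta(y,y)\le C\log(2+|y|).$$

Thus $g$ can be taken bounded.

Suppose $\zeta=1$. Send each charge $q(y)$ to a fixed node, and the total charge from there to infinity. This gives $g=O(\log|x|)$, and $g$ is bounded if $\sum q=0$.

Finite sums of terms $r^t(\log r)^me^{\mathrm i\lambda'\theta}$ are closed under differentiation and under solving Poisson's equation. Taylor expansion therefore lets us add lower-order terms to $e_\lambda$ until its discrete Laplacian is $O(|x|^{-3})$. Subtracting the corresponding $g$ gives $E_\lambda$. For $\lambda=0$, take $E_0=1$.

For (3.1), we use the compactness iteration of [AL]. Let $\varepsilon(t)$ be the uniform distance on $B_t$ from $f$ to the span of the $E_\lambda$ with $|\lambda|<L$. In the continuum, the Fourier expansion gives $\varepsilon(\tau t)\le\frac12\tau^L\varepsilon(t)$ for a fixed small $\tau$.

On the lattice, $\varepsilon(\tau t)\le\tau^L\varepsilon(t)$ for all sufficiently large $t$. Otherwise, normalized counterexamples would converge off $0$ along a subsequence. Suprema over balls are attained on their boundaries, so the limit would contradict the continuum bound.

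Iteration gives $\varepsilon(t)\le C(t/R)^L$. The optimal coefficients at successive scales differ by at most $C(t/R)^Lt^{-|\lambda|}$, and summing over scales gives (3.1). The last assertion follows by passing to the limit in (3.1). ∎

Taking $L$ small gives the Hölder bounds

$$|f(x)|\le C\Big(\frac{1+|x|}R\Big)^\eta\quad(\zeta\ne1),\qquad |\nabla f(x)|\le \frac{C}{1+|x|}\Big(\frac{1+|x|}R\Big)^\eta\quad(\text{all }\zeta), \tag{3.2}$$

for $x\in B_{R/2}$. Also, $\Delta\theta=O(|x|^{-4})$ has total sum zero. The first part of the proof therefore provides a discrete harmonic *angle function* $\theta^\#=\theta+O(1)$, with $|\nabla\theta^\#|\le C/(1+|x|)$.

Write $D_\zeta(A)=\det\Delta^A_\zeta/\det\Delta^A$. The next lemma is proved in [BLV] for $\zeta=-1$, and we follow that argument; see also [IK].

**Lemma 3.2.** *Let $U^\delta$ approximate a Jordan domain $U$ and have one plug, at $z$. Then*

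$$D_\zeta(U^\delta)\sim c\,\big(\operatorname{crad}_U(z)/\delta\big)^{\alpha(1-\alpha)},$$

*where $c>0$ depends only on the plug and $\zeta$.*

*Proof.* Assume $\zeta\ne1$. Deleting finitely many edges multiplies each determinant by a transfer current minor, which has a positive limit as the domain exhausts the lattice. Removing dangling trees changes nothing. So we may take the plug to be $\mathbb Z^2$.

Then $\log D_\zeta(A)$ is the integral of $1-\zeta^{\mathrm{wind}}$ against the random walk loop measure in $A$. For simply connected $U'\subset U$ containing $z$, the Brownian loops in $U$ that leave $U'$ and wind $m\neq 0$ times around $z$ have mass

$$\frac1{2\pi^2m^2}\log\frac{\operatorname{crad}_U(z)}{\operatorname{crad}_{U'}(z)};$$

see [CGK, Wer]. Moreover, $\sum_{m\ne0}(1-\zeta^m)/(2\pi^2m^2)=\alpha(1-\alpha)$.

By [LTF], random walk loops and Brownian loops of diameter comparable to $R$ can be matched within distance $O(\log R)$, up to mass $O(R^{-\eta})$. This gives the asserted dependence on the domain. It remains to prove, for $R\le R'\le2R$, that

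$$\log D_\zeta(B_{R'})-\log D_\zeta(B_R)=\alpha(1-\alpha)\log(R'/R)+O(R^{-\eta}),$$

since these errors are summable over dyadic scales.

Consider the loops in $B_{R'}$ that leave $B_R$. The matching handles those avoiding $B_{\sqrt R}$. It also handles the total mass of those meeting $B_{\sqrt R}$.

Decompose the latter into successive passages between $B_{\sqrt R}$ and $\partial B_R$. By (3.2) and Harnack's inequality, the twisted kernel of each outward passage is at most $CR^{-\eta}$ times the untwisted one. So the integral of $\zeta^{\mathrm{wind}}$ over these loops is $O(R^{-\eta})$. The same holds in the continuum, which proves the claim. ∎

### 3.2. Matrix-valued harmonic measure

Choose smooth crosscuts $S_i$ that cut off disjoint Jordan domains $U_i\subset\Omega$. Each $U_i$ contains $z_i$ and its zipper and stays away from the $p_j$. Choose a second such crosscut $S_i'\subset U_i$, at positive distance from $S_i$. We use the same symbols for their lattice approximations, and put $S=\bigcup S_i$ and $S'=\bigcup S_i'$.

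For $x\in S$, let $K'(x,\cdot)$ be the hitting distribution of $S'$ for the walk killed on the boundary. This walk meets no zipper.

For $x\in S_i'$ and $y\in S_i$, let $K_M(x,y)$ be the value at $x$ of the solution of $\Delta_Mf=0$ in $U_i$ with boundary values $\mathbf 1_yI$. This problem is uniquely solvable, because $M_i$ is triangularizable with unimodular eigenvalues.

By Harnack's inequality, there are measures $\varpi^\delta$ on $S$, of bounded mass, that dominate the hitting distributions of $S$ from all points at least a fixed positive distance from $S$.

**Lemma 3.3.** *Locally uniformly on $\mathcal Y$, we have $|K_M(x,y)|\le C\varpi^\delta(y)$. The measures $K_M(x,\cdot)$ converge weakly to their continuum counterparts, defined by the solutions that are bounded on the domain cut along the zipper.*

*Proof.* Drop the index $i$. The trace of $M$ is fixed, so the Cayley–Hamilton theorem gives $K_M=K^{(0)}I+K^{(1)}M$ with scalar kernels. It therefore suffices to treat one nonscalar $M$.

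If $\zeta\ne\pm1$, take $M$ diagonal. The bound follows from the maximum principle. Convergence follows from compactness and the uniqueness of bounded solutions.

If $\zeta=\pm1$, take $M=\zeta\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For a solution $(f_1,f_2)$, the component $f_2$ is $\zeta$-harmonic.

Choose a multivalued function $\Theta$ that increases by one around the hole. It equals $\theta^\#/2\pi$ in a fixed neighborhood of $z$, and on the cut domain it is supported near the zipper. Away from $z$, we require $\nabla\Theta=O(\delta)$ and $\Delta\Theta=O(\delta^2)$. Then $f_1-\Theta f_2$ has multiplier $\zeta$, and its Laplacian is

$$q(x)=-f_2(x)\,\Delta\Theta(x)+\sum_{y\sim x}\big(\Theta(y)-\Theta(x)\big)\big(f_2(y)-f_2(x)\big).$$

Let $A$ be the supremum of $|f_2|$ inside $S'$. Near the hole, (3.2) gives, in lattice units,

$$|q(x)|\le CA\,\delta^\eta(1+|x|)^{\eta-2}.$$

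Elsewhere, Caccioppoli's inequality gives $\|q\|_{\ell^2}\le CA\delta$; it applies up to $\partial\Omega^\delta$, where $f_2$ vanishes. Since $|G_\zeta|$ is bounded by the ordinary Green's function, which has a logarithmic singularity, we obtain $\|G_\zeta q\|_\infty\le CA$.

For boundary data supported at $y$, we have $A\le C\varpi^\delta(y)$, which gives the asserted bound. For continuous boundary data, the solutions are uniformly bounded, and every subsequential limit solves the continuum problem. That solution is unique, by applying scalar uniqueness first to $f_2$ and then to $f_1$. ∎

### 3.3. Convergence of the generating function

At hole $i$, the exponents with $|\lambda|<k_i/2$ are exactly the $k_i$ numbers

$$\Lambda_i=\Big\{\frac{\sigma_i-k_i+1}2,\ \frac{\sigma_i-k_i+3}2,\ \dots,\ \frac{\sigma_i+k_i-1}2\Big\}.$$

Summing arithmetic progressions over $\Lambda_i$ gives

$$\sum_{\lambda>0}\lambda-\tfrac12\alpha_i(1-\alpha_i)=h_i,\qquad \sum_{\lambda<0}|\lambda|-\tfrac12\alpha_i(1-\alpha_i)=\bar h_i . \tag{3.3}$$

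Define $c(\mathbb G_i,\sigma_i)$ as the constant of Lemma 3.2 multiplied by $\det(E_\lambda(x_a))$, where $\lambda\in\Lambda_i$ and $x_a$ runs over the nodes of the plug.

**Proposition 3.4.** *Locally uniformly on $\mathcal Y$, we have $\delta^{-\mathsf h}F^\delta\to\prod_ic(\mathbb G_i,\sigma_i)\,\mathcal F$, where $\mathcal F$ does not depend on the plugs.*

*Proof. Step 1: a bordered determinant.* Take the Schur complement of $\Delta_M$ on $S\cup S'$. Outside the $U_i$ the connection is trivial, and in $U_i$ its Laplacian has determinant $(\det\Delta_{\zeta_i}^{U_i})^2$. Hence

$$\mathcal D^2=\prod_iD_{\zeta_i}(U_i)^2\ \frac{\det(1-K'K_M)}{\det(1-K'K_I)}. \tag{3.4}$$

Solving alternately off $S$ and off $S'$ gives

$$\langle v_a,G_M(x_a,x_b)v_b\rangle=\mathsf g_{ab}+\mathsf r_a(1-K'K_M)^{-1}\mathsf c_b .$$

Here $\mathsf r_a$ is the twisted hitting distribution of $S$ from $x_a$, paired with $v_a$, and

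$$\mathsf g_{ab}=\langle v_a,G_M^{V\setminus S}(x_a,x_b)v_b\rangle,\qquad \mathsf c_b=\big(G_M^{V\setminus S'}(\cdot,x_b)+K'G_M^{V\setminus S}(\cdot,x_b)\big)v_b\big|_S .$$

Therefore

$$F^2=\frac{\prod_iD_{\zeta_i}(U_i)^2}{\det(1-K'K_I)}\ \det\begin{pmatrix}\mathsf g&\mathsf r\\-\mathsf c&1-K'K_M\end{pmatrix}. \tag{3.5}$$

On $\mathcal Y$, each $v_i$ is an eigenvector of $M_i$. Thus $\mathsf r_a$ and $\mathsf c_a$ are $\zeta_i$-harmonic in the position of a node of hole $i$. Moreover, $\mathsf g_{ab}=0$ unless $a$ and $b$ belong to different boundary groups, since $\langle v,v\rangle=0$.

*Step 2: fusion.* By (2.2), $F$ is alternating and multilinear in the evaluations at the nodes of one hole.

Choose a finite vertex set containing these nodes, on which the $E_\lambda$, $\lambda\in\Lambda_i$, are independent. Choose a basis of the linear functionals supported there. It consists of functionals $\ell_\lambda$ dual to the $E_\lambda$, and further functionals that kill all the $E_\lambda$.

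Apply Lemma 3.1 with $L=k_i/2$. On bounded $\zeta_i$-harmonic functions, $\delta^{-|\lambda|}\ell_\lambda$ is bounded and converges to $a_\lambda$. The further functionals are $O(\delta^{k_i/2})$. The wedge product of the node evaluations thus equals

$$\det(E_\lambda(x_a))\bigwedge_{\lambda\in\Lambda_i}\ell_\lambda$$

plus terms of strictly higher order in $\delta$.

At a boundary group, replace the evaluations by their successive differences, as in [KLPR]. By Schwarz reflection, the $m$-th one, multiplied by $\delta^{-m}$, converges to $\partial_{\rm tan}^{m-1}\partial_{\rm n}$ at $p_j$, for $1\le m\le s_j$.

*Step 3: convergence of the square.* Rescale the rows and columns of (3.5) accordingly. The rows are dominated by $C\varpi^\delta$ and converge weakly. The columns converge uniformly, and $\mathsf g$ converges.

By Lemma 3.3, the density of $K'K_M(x,\cdot)$ with respect to $\varpi^\delta$ is bounded. It is equicontinuous in $x$ by the gradient and Beurling estimates.

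Hadamard's inequality now bounds the $m$-th term of the Fredholm series by $C^{m}m^{m/2}/m!$. Each term converges, since a partition of unity in $x$ reduces it, up to a uniformly small error, to finitely many weak limits. The same bound shows that the higher-order terms from Step 2 are negligible.

The denominator in (3.5) has a positive limit, because the walk is killed on the boundary. Lemma 3.2 and (3.3) now show that $\delta^{-2\mathsf h}F^2$ converges locally uniformly.

*Step 4: the sign.* Consider the point of $\mathcal Y$ where $M_i=\operatorname{diag}(\bar\zeta_i,\zeta_i)$ and $v_i=(1,0)$. There $\mathcal D>0$ by (2.1). Also $|K_M|\le K_I$ entrywise, so the limit of $\det(1-K'K_M)$ is nonzero.

In a neighborhood of this point, both factors of (2.2) therefore converge after rescaling. The functions $\delta^{-\mathsf h}F^\delta$ are holomorphic and locally bounded on the connected manifold $\mathcal Y$. Vitali's theorem finishes the proof. ∎

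### 3.4. Proof of Theorem 1.1

Theorem 2.2 and Proposition 3.4 give (1.3), with

$$\mathcal Z_\Phi=\int_{\mathcal Y}\mathcal F\,d\mu_\Phi . \tag{3.6}$$

The lattice positions of the marked points were arbitrary convergent sequences. A diagonal argument therefore gives continuity of $\mathcal F$ and of $\mathcal Z_\Phi$.

For the last assertion, take a large square hole. Suppose that a nontrivial combination of its functions $E_\lambda$, $|\lambda|<k/2$, vanishes on the boundary of the hole. Extended by zero, it is $\zeta$-harmonic on $\mathbb Z^2$, with growth $o(|x|^{k/2})$.

Letting $R\to\infty$ in (3.1) shows that it is a combination of the corresponding functions for $\mathbb Z^2$. These are independent on a large square, a contradiction. Hence some choice of $k$ nodes has $\det(E_\lambda(x_a))\ne0$. ∎

## 4. CFT properties of the limits

### 4.1. Proof of property (COV)

The function $\mathcal F$ is built from harmonic measures and Green's functions, the factors $\operatorname{crad}_{U_i}(z_i)^{\alpha_i(1-\alpha_i)}$, and wedge products of coefficient functionals. The harmonic measures and Green's functions are conformally invariant.

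Under a conformal change of coordinate at $z_i$, the mode $e_\lambda$ is multiplied by $\varphi'(z_i)^\lambda$ if $\lambda\geq0$, and by $\overline{\varphi'(z_i)}^{\,|\lambda|}$ if $\lambda<0$, up to higher modes of the same sign. The transformation of $(a_\lambda)_{\lambda\in\Lambda_i}$ is thus triangular. Combining its determinant with the conformal radius gives the weights $(h_i,\bar h_i)$, by (3.3).

At $p_j$, the transformation is triangular with diagonal entries $|\varphi'(p_j)|^m$, $1\le m\le s_j$, which gives $b_j$. So $\mathcal F$ is covariant, and so is (3.6). ∎

### 4.2. Proof of property (POS)

Throughout this subsection, $\sigma=0$ and the nodes of each plug can be joined to infinity by disjoint paths.

**Proposition 4.1.** *With one plug of valence $k$ at $z$, the probability that the branches from its nodes are disjoint is asymptotic to*

$$c\,\big(\delta/\operatorname{crad}_\Omega(z)\big)^{(k^2-1)/4},\qquad c>0 .$$

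*Proof.* Here $\zeta=(-1)^{k-1}$. Let $H_\zeta$ be the twisted exit distribution on boundary edges. For distinct vertices $y_1,\dots,y_k$ fixed in the plug, Lemma 2.1 with diagonal $M$ gives

$$D_\zeta(V)\sum_{\mathsf e_1<\dots<\mathsf e_k}\det\big(H_\zeta(y_a,\mathsf e_b)\big)=\sum_\gamma\pm\, w(\gamma)\,D_\zeta(V\setminus\gamma). \tag{4.1}$$

The boundary edges are ordered from the end of the zipper, and $\gamma$ runs over disjoint branches from the $y_a$.

By Lemma 3.1, the rescaled measures $\ell_\lambda H_\zeta$ are dominated by a multiple of harmonic measure and converge weakly. In the unit disc, their limits are $e^{-\mathrm i\lambda\theta}d\theta/2\pi$. The determinant $\det(e^{-\mathrm i\lambda\theta_b})$ is a nonzero constant times

$$\prod_{a<b}\sin\frac{\theta_b-\theta_a}2,$$

whose integral over ordered angles is positive. By Lemma 3.2 and covariance, the left side of (4.1) is therefore

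$$\big(c'\det(E_\lambda(y_a))+o(1)\big)\big(\delta/\operatorname{crad}_\Omega(z)\big)^{(k^2-1)/4},\qquad c'\ne0.$$

When the $y_a$ are the nodes, all signs in (4.1) agree and $D_\zeta(V\setminus\gamma)=1$. This proves the asymptotics with some $c\ge0$.

To prove $c>0$, choose the $y_a$ with $\det(E_\lambda(y_a))\ne0$. In $V\setminus\gamma$, the zipper may be taken to end next to $y_1$, where the Green's function is bounded. So $D_\zeta(V\setminus\gamma)\le C$. Hence the branches from the $y_a$ are disjoint with probability at least a constant times $\delta^{(k^2-1)/4}$.

Take a fixed square containing $k$ disjoint circuits around the nodes and the $y_a$. Given a tree with those branches disjoint, contract its components outside the square, giving each boundary edge its own root.

Removing fewer than $k$ vertices spares one circuit, one branch, and one of $k$ disjoint paths from the nodes across the circuits. By Menger's theorem, the nodes can be joined disjointly to roots. These paths extend to a wired tree that agrees with the original outside the square. This modification is boundedly many-to-one, so $c>0$. ∎

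We now separate and glue the arms. Fix a small $r$. Around each marked point, let $Q^t$ be the square of half-side $tr$, intersected with the domain. Put $x=(k^2-1)/4$ at a hole and $x=s(s+1)/2$ at a group.

In the wired UST of $Q^t$, consider the event that the branches from the nodes are disjoint and, at a group, do not end on $\partial\Omega^\delta$. It has probability $\asymp\delta^x$. At a hole, this is Proposition 4.1. At a group, it follows in the same way from Fomin's determinant, since the functionals $\partial_{\rm tan}^{m-1}\partial_{\rm n}$ are independent.

*Separation.* In $Q^4$, this event implies that the nodes lie in distinct components of the tree restricted to $Q^{1/4}$, none meeting $\partial\Omega^\delta$. The latter event is decreasing. Wiring $\partial Q^{1/4}$ stochastically decreases the tree, so its probability is at most $C\delta^x$.

Condition on the edges in $Q^{1/4}$, and run Wilson's algorithm from the nodes. Suppose a walk comes within $\epsilon r$ of an earlier branch, or of $\partial\Omega^\delta$, inside $Q^2\setminus Q^{1/2}$. By Beurling's estimate, it then avoids hitting it with probability at most $C\sqrt\epsilon$. So for a fixed small $\epsilon$, the branches are disjoint and $\epsilon r$-separated in this annulus with probability at least $c\delta^x$.

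Let $\omega$ be the collection of their initial segments, up to first hitting $\partial Q^1$. For a tip $y$, let $\operatorname{Es}_\omega(y)$ be the probability that a walk from $y$ travels distance $\epsilon r/10$ without returning to $\omega$. The total weight of completions of $\omega$ is at most $C\prod_y\operatorname{Es}_\omega(y)$. Hence

$$\sum_{\omega\text{ separated}}w^{Q^4}(\omega)\prod_y\operatorname{Es}_\omega(y)\ge c\,\delta^x. \tag{4.2}$$

*Gluing.* Fix a class on which $\Phi>0$, and separated segments at every marked point. Outside the squares $Q^1$, join the tips by disjoint tubes realizing this class up to twists. Their widths can be bounded below, and their lengths above, uniformly in the tips.

Near its tip, each segment lies in a half-plane. By [Mas, Proposition 3.5], a walk conditioned to escape from such a tip leaves within angle $\pi/4$ of the outward normal with probability bounded below. Thus the walks joining tips $y,y'$ within their tube and the two small end balls have total weight at least $c\operatorname{Es}(y)\operatorname{Es}(y')$.

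Walks in different tubes are disjoint, so their loop-erasures complete the segments to a system of the required type. Finally, $w^V(\bigcup\omega)\ge\prod w^{Q^4}(\omega)$, by monotonicity of Green's functions in the domain. Multiplying the bounds (4.2) gives $Z^\delta[\Phi]\ge c\,\delta^{\mathsf h}$. ∎

### 4.3. Proof of property (PDE)

We prove the equations for $\mathcal F$ in $\mathbb H$, with $(M,v)$ near the diagonal point of Proposition 3.4, where the Fredholm determinant does not vanish. After testing against a smooth function of the marked points, the equations are holomorphic identities on $\mathcal Y$. They therefore extend to all of $\mathcal Y$, and then to (3.6).

*Boundary fields.* Near $p$, Schwarz reflection gives

$$\pi\,\partial_{\rm n}\partial_{\rm n}G_M(x,y)=(x-y)^{-2}I+\text{an analytic function}.$$

Write $\psi_u(x)$ for the insertion of $\sqrt\pi\,\partial_{\rm n}$ at a real point $x$, with vector $u$. Write $[X]$ for the resulting function $\mathcal F$, with fields $X$ near $p$ and the original insertions at the other marked points.

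By (2.2), these quantities obey Wick's rule, with singular contraction $\langle u,u'\rangle/(x-y)^2$. They are thus correlations of symplectic fermions [Kau]. Let $\psi_1,\psi_2$ correspond to the standard basis. The stress tensor $\mathsf T={:}\psi_2\psi_1{:}$ has central charge $-2$, and the fused insertion at $p$ is a multiple of

$$\phi_s={:}\psi_u\,\partial\psi_u\cdots\partial^{s-1}\psi_u{:}\,.$$

*Ward identity.* Displace the boundary inward by $\epsilon\nu(\xi)$, where $\nu$ is smooth and supported away from the $U_i$ and the insertions. Let a dot denote the derivative at $\epsilon=0$, and let $G^{\rm out}$ be the ordinary Green's function outside $S'$. Hadamard's formula gives

$$\dot K'(x,\cdot)=-\int\nu(\xi)\,\partial_{\rm n}G^{\rm out}(x,\xi)\,\partial_{\rm n}K'(\xi,\cdot)\,d\xi,$$

and the same formula for $G^{\rm out}$. The kernel $K_M$ does not change. Differentiating the resolvent and (3.4), we obtain

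$$\dot G_M(x,y)=-\int\nu(\xi)\,\partial_{\rm n}G_M(x,\xi)\,\partial_{\rm n}G_M(\xi,y)\,d\xi,$$

$$\frac{\dot{\mathcal D}}{\mathcal D}=\frac12\int\nu(\xi)\operatorname{tr}\partial_{\rm n}\partial_{\rm n}(G_M-G_I)(\xi,\xi)\,d\xi .$$

By Wick's rule, these say that the derivative of $[X]$ is $-\frac1\pi\int\nu(\xi)\,[\mathsf T(\xi)X]\,d\xi$.

The perturbed domain is mapped onto $\mathbb H$ by

$$z\mapsto z+\frac\epsilon\pi\int\frac{\nu(\xi)\,d\xi}{z-\xi}+o(\epsilon).$$

Comparing with the covariance of $\mathcal F$ gives, for any product $X$ of fields $\psi$ at distinct points,

$$[\mathsf T(\xi)X]=\sum_y\Big(\frac{h_y}{(\xi-y)^2}+\frac{\partial_y}{\xi-y}\Big)[X]. \tag{4.3}$$

The sum is over all insertion points and the $\bar z_i$.

Now Wick order the fields of $X$, differentiate them, and merge them at $p$ into a field $A$. Their terms in (4.3) become a polynomial in $(\xi-p)^{-1}$ without constant term. By Wick's rule, the Laurent expansion of the left side is $\sum_m(\xi-p)^{m-2}[L_{-m}A]$. Comparing regular parts gives

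$$[L_{-m}A]=\mathcal L_{-m}[A] \tag{4.4}$$

for $m\ge2$. For $m=1$, this identity is translation invariance.

*The null vector.* Let $b(s)=s(s+1)/2$, and let $\operatorname{ch}_s$ be the character of the $(s+1)$-dimensional representation of $\mathrm{SL}_2$. By Jacobi's triple product, the fermionic Fock space has character

$$\prod_{m\ge1}(1+tq^m)(1+t^{-1}q^m)=\sum_{s\ge0}\operatorname{ch}_s(t)\,\frac{q^{b(s)}(1-q^{s+1})}{\prod_{m\ge1}(1-q^m)} .$$

The Virasoro algebra commutes with $\mathrm{SL}_2$, and $\phi_s$ is the vector of lowest conformal weight in the $s$-th multiplicity space. At level $s+1$, this space has dimension one less than the Verma module of weight $b(s)$. So the map from that Verma module has a kernel at level $s+1$.

At $c=-2$, its maximal proper submodule is generated by the Benoit–Saint-Aubin singular vector at level $s+1$; see [BSA] and [KLPR, Section 4.2]. This vector therefore maps to zero. Applying (4.4) repeatedly gives the equation in (PDE), and completes the proof of Theorem 1.2. ∎
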